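\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathfrak H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\bF}{\mathbf F}
\newcommand{\nn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{\bf Percolation crossing formulas, Painlev\'e VI\\ and higher-order modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P_k$ be the scaling limit of the probability that a rectangle has $k$ disjoint open crossings, in critical site percolation on the triangular lattice. Thus $P_1$ is Cardy's formula, and $P_{2n-1}$ is the probability of at least $n$ crossing clusters. We prove that (i) the generating function of the $P_k$ is tied, by two bilinear differential identities, to an explicit Fredholm determinant governed by the sixth Painlev\'e equation, (ii) every $P_k$, and every moment of the number of crossing clusters, is a higher-order modular form on $\Gamma(2)$, and the orders that occur are unbounded, and (iii) the two identities produce all these functions from Cardy's formula by quadratures.

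This supplies a connection between crossing formulas of the kind anticipated by Diamantis and Kleban.
\end{abstract}

\section{Introduction}

The crossing formulas of critical percolation on a rectangle of aspect ratio $r$ have modular properties in the variable $z=ir$. Kleban and Zagier \cite{KZ} studied this for the two classical formulas. The first is Cardy's probability $\Pi_h$ of a horizontal crossing \cite{C}, established by Smirnov \cite{S}. Its derivative is a multiple of $\eta^4$. The second is Watts' probability $\Pi_{h\bar v}$ of a horizontal crossing without a vertical one \cite{W}, established by Dub\'edat \cite{D}. Its derivative is a second-order modular form, a notion introduced in \cite{KZ} and \cite{CDO}.

Diamantis and Kleban \cite{DK} then showed that the three crossing densities of \cite{SKZ} are second-order forms on $\Gamma(2)$. These densities encode $\Pi_h$, $\Pi_{h\bar v}$ and the mean number $\mathcal N_h$ of crossing clusters \cite{C3,HS}. They could be characterized with no physical input beyond Cardy's formula, and from this the authors inferred that some unknown structure should connect all crossing formulas.

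The purpose of this paper is to exhibit such a structure. Let $P_k$ be the probability of $k$ disjoint open horizontal crossings. By colour switching, the three known formulas are linear combinations of the $P_k$:
\[
\Pi_h=P_1,\qquad \Pi_{h\bar v}=2(P_2-P_3+P_4-\cdots),\qquad \mathcal N_h=P_1+P_3+P_5+\cdots .
\]
For the individual $P_k$ the literature provides exponents \cite{C2,ADA,LSW,SW}, tail bounds \cite{A} and simulations \cite{SK}. Recent exact formulas, for the annulus \cite{SXZ,MW} and for four boundary points \cite{Cai}, concern other geometries.

Theorem \ref{main} gives two bilinear identities between the generating function of the $P_k$, in a variable $y$, and a Hankel determinant with parameter proportional to $y^3-y$. Proposition \ref{dettop} shows that this determinant yields a solution of Painlev\'e VI.

Theorem \ref{modular} proves that every $P_k$, the probability of exactly $n$ crossing clusters for every $n$, and all moments of the number of crossing clusters are higher-order modular forms on $\Gamma(2)$. The $m$th moment has order at least $m+1$. So the forms of \cite{KZ,DK} belong to the first levels of an infinite hierarchy. The proof also explains the modularity. The probabilities and moments are Taylor coefficients at $y=0,\pm1$, where $y^3-y$ vanishes. At these points the Painlev\'e solution is trivial, and perturbation theory around it involves only quadratures.

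Theorem \ref{unique} shows that the identities determine every $P_k$, starting from Cardy's formula. For example, in terms of the cross-ratio $\lambda$,
\begin{equation}\label{P2}
P_2(\lambda)=\frac{\sqrt3}{4\pi}\left((1-\Pi_h(\lambda))\log\frac1{1-\lambda}
+4\int_0^\lambda\log\frac1{1-u}\,d\Pi_h(u)\right).
\end{equation}

The proofs rest on a one-parameter family of discrete holomorphic observables. (Hongler and Smirnov \cite{HS} asked whether further computable observables exist.) We use the loop representation and the grouping argument of Khristoforov and Smirnov \cite{KS}; see also \cite{KSS}. The new ingredient is to weight the crossing interfaces below and above the marked point by numbers $a$ and $b$ with $a^2-ab+b^2=1$. The limits then solve a matrix boundary value problem whose monodromy does not depend on $r$.

Several other ideas have precedents. The form of Painlev\'e VI that we meet is the non-autonomous Euler top, as in \cite{LOZ}. Our heat equation, and the use of the three-arm exponent at its singular point, have counterparts in the SLE treatment of the annulus \cite{D2,MW}. The shape of our identities was suggested by the bilinear relations between conformal blocks of Bershtein and Shchechkin \cite{BS,BS2}. A linear system with Painlev\'e coefficients also occurs in Rumanov's work on the Tracy--Widom law with $\beta=6$ \cite{R,GIKM}. No conformal field theory is used in the proofs.

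\section{Crossing probabilities}

Colour the hexagons of a honeycomb lattice of mesh $\delta$ open or closed, independently with probability $1/2$. A \emph{quad} is a Jordan domain whose boundary is divided into left, bottom, right and top sides. Its cross-ratio is the number $\lambda\in(0,1)$ for which it is conformally equivalent to the upper half-plane with left side $[0,\lambda]$ and right side $[1,\infty]$. For the rectangle $\Omega=[0,r]\times[0,1]$, this is the modular function $\lambda(z)=\theta_2^4/\theta_3^4$ at $z=ir$. A prime always means $d/d\lambda$. We set
\begin{equation}\label{time}
\vartheta:=\lambda(1-\lambda)\frac d{d\lambda},\qquad \mu:=\frac{\pi^2}3\theta_3(ir)^4,
\qquad\text{so that}\qquad -\frac{2\pi}3\frac{d}{dr}=2\mu\vartheta .
\end{equation}

A \emph{crossing} is a monochromatic path of hexagons from the left side to the right side. Let $\Phi$ be the maximal number of disjoint open crossings, and $N$ the number of open clusters containing a crossing. Let $\Phi^*$ be the maximal number of disjoint crossings whose colours, read upwards, are open, closed, open, and so on. Then $N=\lceil\Phi^*/2\rceil$. We use the following known facts.

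\begin{enumerate}
\item[(F1)] (Russo--Seymour--Welsh, \cite{G}.) For some $c>0$, an annulus with radii $\delta\le\eps<\eps'$ contains surrounding circuits of both colours, except with probability $O((\eps/\eps')^c)$.
\item[(F2)] (Colour switching, \cite{ADA,SW}.) $\Phi$ and $\Phi^*$ have the same law.
\item[(F3)] (Convergence of the exploration path to SLE$_6$, \cite{S,CN}; see \cite[Section 3]{SW} and \cite{LSW}.) The limit $P_k:=\lim_{\delta\to0}\PP(\Phi\ge k)$ exists and is a continuous function of $\lambda$ alone. We have $P_k\asymp\lambda^{k(k+1)/6}$ as $\lambda\to0$ and $P_k\to1$ as $\lambda\to1$. Also $P_1=\Pi_h$, where $\Pi_h'$ is a multiple of $(\lambda(1-\lambda))^{-2/3}$.
\item[(F4)] (\cite{A}, with (F2).) In $\Omega$ we have $\PP(\Phi\ge k)=O(e^{-ck^2})$, uniformly in $\delta$ and locally uniformly in $r$. Moreover $P_{j+k}\le P_jP_k$, by the BK inequality \cite{G}.
\end{enumerate}

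Outside Section \ref{obs}, the letters $\Phi$ and $N$ refer to the limiting laws. With $P_{-1}=P_0=1$, define the entire function of $y$
\begin{equation}\label{Gdef}
G(y)=G(y,\lambda):=\frac{1+y}2\,\E[y^\Phi]=\frac12\sum_{k\ge0}(P_{k-1}-P_{k+1})\,y^k .
\end{equation}
By (F2), $\PP(N\ge n)=P_{2n-1}$ and $\E[y^{2N}]=G(y)+G(-y)$. Next let
\begin{equation}\label{taudef}
\tau(\xi)=\tau(\xi,\lambda):=\det\left(\delta_{mn}+\frac{2\xi\,\lambda^{(m+n)/2}}{m+n}\right)_{m,n\ge1}
=1+\sum_{j\ge1}\tau_j(\lambda)\,\xi^j .
\end{equation}
Here $\tau_j=O(\lambda^{j(j+1)/2})$, and $\tau_1$ equals $\ell:=\log\frac1{1-\lambda}$. Finally, put
\[
\kappa:=\frac{3\sqrt3}{4\pi},\qquad
\cC f:=(\lambda(1-\lambda))^{1/3}\bigl((\lambda(1-\lambda))^{2/3}f'\bigr)',\qquad
\cR f:=\bigl(\lambda(1-\lambda)f'\bigr)'' .
\]
The kernel of $\cC$ is spanned by $1$ and $\Pi_h$.

\begin{thm}\label{main}
The function $G$ is smooth in $\lambda$. With $G=G(y)$ and $\tau=\tau(\kappa(y^3-y))$, both
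\begin{equation}\label{ids}
3\,G'\,\tau-G\,\tau'\qquad\text{and}\qquad 9\,(\cC G)\,\tau'-G\,\cR\tau
\end{equation}
are even functions of $y\in\C$, for every $\lambda\in(0,1)$.
\end{thm}

The proof is completed in Section \ref{hof}. We first relate $\tau$ to Painlev\'e VI. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Let $J$ be the linear map on traceless $2\times2$ matrices given by
\[
J\sigma_k=J_k\sigma_k,\qquad (J_1,J_2,J_3):=(\lambda-2,\ 1-2\lambda,\ 1+\lambda).
\]
We call a traceless matrix function $S(\lambda)$ a \emph{top} if $S^2=1$ and
\begin{equation}\label{top}
6\,\vartheta S=[JS,S].
\end{equation}
For $S=\left(\begin{smallmatrix}m_3&m_1+m_2\\ m_1-m_2&-m_3\end{smallmatrix}\right)$, these conditions read $m_1^2-m_2^2+m_3^2=1$ and
\begin{equation}\label{euler}
m_1'=\frac{m_2m_3}{1-\lambda},\qquad m_2'=\frac{m_3m_1}{\lambda(1-\lambda)},\qquad m_3'=\frac{m_1m_2}{\lambda}.
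\end{equation}
The function $\sigma=\lambda m_3^2-(1-\lambda)m_1^2$ then has $\sigma'=m_1^2+m_3^2=1+m_2^2$. Hence it satisfies
\[
\bigl(\lambda(1-\lambda)\sigma''\bigr)^2=4(\sigma'-1)(\lambda\sigma'-\sigma)(\sigma+(1-\lambda)\sigma'),
\]
which is a case of the sigma form of Painlev\'e VI. We write $f\wedge g$ for the determinant of two vectors in $\C^2$.

\begin{prop}\label{dettop}
Let $v=(\tau(-\xi),\tau(\xi))^t$. For small $\xi\neq0$, locally uniformly in $\lambda$, the matrix $S$ defined by $Sv=v$ and $Sv'=-v'$ is a top. It extends holomorphically to $\xi=0$, where it equals $\sigma_1$.
\end{prop}

\begin{proof}
Write $v=(p,q)^t$, $\rho=q/p$ and $D=\lambda\,d/d\lambda$. Put $\hat p=Dp/p$, $\hat q=Dq/q$ and $\Delta=\hat q-\hat p$. The entries of $S$ are given by
\begin{equation}\label{entries}
m_3=\frac{\hat p+\hat q}{\Delta},\qquad u_+:=\frac{m_1+m_2}2=\frac{1-m_3}{2\rho},\qquad
u_-:=\frac{m_1-m_2}2=\frac{\rho(1+m_3)}2 .
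\end{equation}
Since $\Delta=2\xi D\ell+O(\xi^3)$ and $\hat p+\hat q=O(\xi^2)$, the last assertion is clear.

We now use commutator identities, in the manner of \cite{TW}. Let $t=\sqrt\lambda$, $e=(t^n)_{n\ge1}$ and $\nn=\diag(1,2,\dots)$. Let $1+K$ be the matrix in \eqref{taudef}, and $R_\pm=(1\pm K)^{-1}$. Put $c_\pm=e^tR_\pm e$, and let $d_\pm$ be the first entry of $R_\pm e$. All vectors below decay exponentially, so the manipulations are justified.

We have $De=\nn e/2$ and $DK=\xi ee^t$, so $\hat q=\xi c_+$ and $\hat p=-\xi c_-$. Set $k=2\xi\nn^{-1}e$. The relation $(1+K)\nn=\nn(1-K)+2\xi ee^t$ gives
\[
\rho=1+e^tR_-k,\qquad \nn R_-=R_+\nn+2\xi R_+ee^tR_- .
\]
Combine the second formula with $Dc_\pm=e^t\nn R_\pm e\mp\xi c_\pm^2$ and $D(R_+e)=\frac12R_+\nn e-\xi c_+R_+e$. This yields
\begin{equation}\label{tw1}
D(\hat p+\hat q)=-\Delta^2,\qquad D(\rho d_+)=\tfrac12\rho d_- .
\end{equation}
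Next define $(Xf)_n=(n+1)f_{n+1}+(n-1)f_{n-1}-(t+t^{-1})nf_n$, and let $\mathbf e_1=(1,0,\dots)^t$. Directly,
\[
Xe=(t-t^{-1})e,\qquad e^tX=-\mathbf e_1^t,\qquad XK+KX=-k\,\mathbf e_1^t .
\]
Thus $XR_+-R_-X=R_-k\,\mathbf e_1^tR_+$. Pairing with $e$ on both sides gives $\rho d_+=(t^{-1}-t)c_-$. Changing the sign of $\xi$ gives $d_-/\rho=(t^{-1}-t)c_+$. With $\Lambda=(1+\lambda)/(1-\lambda)$, the second equation of \eqref{tw1} and its image under $\xi\to-\xi$ become
\[
2D\hat p=\Lambda\hat p-\rho^2\hat q,\qquad 2D\hat q=\Lambda\hat q-\rho^{-2}\hat p .
\]
These imply $Dm_3=u_+^2-u_-^2$. Their sum, compared with the first equation of \eqref{tw1}, gives $2\Delta=\rho u_--u_+/\rho-\Lambda m_3$. Differentiating \eqref{entries} with $D\rho=\Delta\rho$, we obtain $Du_\pm=\pm\frac12m_3(\Lambda u_\pm+u_\mp)$. The equations for $m_3,u_+,u_-$ are equivalent to \eqref{euler}.
\end{proof}

\begin{rem}
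Cauchy's determinant formula gives
\[
\tau_j=\sum_{1\le n_1<\dots<n_j}\ \prod_k\frac{\lambda^{n_k}}{n_k}\prod_{k<l}\left(\frac{n_l-n_k}{n_l+n_k}\right)^2 .
\]
So all the ingredients of \eqref{ids} other than $G$ are explicit power series.
\end{rem}

\section{A holomorphic observable}\label{obs}

Approximate $\Omega$ by rows of hexagons, symmetrically with respect to both axes of $\Omega$. Adjoin a \emph{bottom face} along the whole bottom side and a \emph{top face} along the whole top side. We work on the graph formed by the lattice edges that separate two faces, each edge being subdivided at its midpoint. Its vertices of degree one lie on the left and right sides, and we call them \emph{terminals}.

A \emph{configuration} is a set of half-edges with even degree at every midpoint and at every non-terminal vertex. Configurations are exactly the sets of interfaces of those colourings of the faces in which the bottom face is closed. A path of the configuration joining a left terminal to a right terminal is a \emph{crossing interface}. The number $\nu$ of these is $\Phi^*$ or $\Phi^*+1$, and it is even exactly when the top face is closed. So under the uniform measure
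\begin{equation}\label{nu}
\E[y^\nu]\to G(y)\qquad(\delta\to0).
\end{equation}

A configuration with a \emph{defect} at a midpoint $w$ is defined in the same way, except that its degree at $w$ is one. It contains a path $\gamma$ from $w$ to a terminal. Let $j$ and $k$ be the numbers of its crossing interfaces that pass below and above $w$, respectively. Using the uniform measure on these configurations, set
\[
U_\delta(w;a,b)=\E[a^jb^k;\ \gamma\text{ ends on the left}],\qquad
V_\delta(w;a,b)=\E[a^jb^k;\ \gamma\text{ ends on the right}].
\]
Let $\omega=e^{2\pi i/3}$. For $s\in\C^*$ define $a=a(s)$ and $b=b(s)$ by
\begin{equation}\label{ab}
s=-(\omega a+\omega^2b),\qquad s^{-1}=-(\omega^2a+\omega b).
\end{equation}
This parametrizes the conic $a^2-ab+b^2=1$. Our observable is
\[
F_\delta(w,s):=U_\delta(w;a,b)+s\,V_\delta(w;a,b).
\]

\begin{lem}\label{CR}
If $w_0,w_1,w_2$ are the midpoints around a vertex $o$ of degree three, in counterclockwise order, then $\sum_m\omega^mF_\delta(w_m,s)=0$.
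\end{lem}

\begin{proof}
As in \cite{KS}, we group the configurations in triples. Take a set of half-edges whose only non-terminal point of odd degree is $o$, and add to it, modulo $2$, the half-edge $ow_m$. For each $m$ this is a bijection onto the configurations with a defect at $w_m$.

The three resulting weights are equal unless three disjoint paths run from $o$ to terminals which are not all on the same side. In that case the terminals have the same cyclic order as the $w_m$. If they are (upper left, lower left, right), the weights are proportional to $(a,b,s)$. If they are (left, lower right, upper right), the weights are proportional to $(1,sb,sa)$. By \eqref{ab}, both $a+\omega b+\omega^2s$ and $1+\omega sb+\omega^2sa$ vanish.
\end{proof}

\begin{lem}\label{holder}
The functions $U_\delta$ and $V_\delta$ are bounded and H\"older continuous in $w$, uniformly in $\delta$ and locally uniformly in $(a,b,r)\in\C^2\times(0,\infty)$.
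\end{lem}

\begin{proof}
Condition on $\gamma$. The rest of the configuration comes from a colouring conditioned to give a single colour to all faces touching $\gamma$. Paths of the other colour are then no more likely than in ordinary percolation. There are at least $(j+k)/2-1$ disjoint crossings of that colour. So (F4) bounds all exponential moments of $j+k$.

Let $|w-w'|=\eps$ be small, and join $w$ to $w'$ by a path $\pi$ of diameter $O(\eps)$. Adding $\pi$ modulo $2$ moves the defect to $w'$ and preserves the uniform measure. By Cauchy--Schwarz, it suffices to show that this changes $j$, $k$ or the final side of $\gamma$ only with probability $O(\eps^c)$.

Suppose that $w$ is at distance at least $\sqrt\eps$ from $\partial\Omega$. Nothing changes unless $\pi$ meets a path that joins two terminals. Such a path is bordered by hexagons of the colour opposite to that along $\gamma$. So (F1), applied conditionally on $\gamma$, gives the bound.

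Otherwise $\pi$ lies in a disc of radius $2\sqrt\eps$ centred on $\partial\Omega$. Add a fixed path from $w$ to a terminal which, outside this disc, only uses edges of the top or bottom face. This produces a uniform colouring. By (F1), except with probability $O(\eps^c)$, there are paths of both colours that cut off the disc within distance $\eps^{1/4}$. The original configuration can leave the region cut off by such a path only through an edge between an end of the path and the top or bottom face.

If both ends lie on a vertical side, nothing leaves. If both lie on a horizontal side, the region contains no terminal, so by parity exactly one strand leaves. If both paths cut off a corner, then for one of the two colours the edge in question is vacant, and nothing leaves. In each case, adding $\pi$ changes none of the three quantities.
\end{proof}

For each $r$, fix subsequential limits $U,V$ as $\delta\to0$, and let $F=U+sV$. It is continuous on $\Omega$ and holomorphic in $s$. Lemma \ref{CR} says that the discrete integrals of $F_\delta$ around the triangles of the dual lattice vanish. By Morera's theorem, $F$ is holomorphic inside $\Omega$.

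For $w$ on a terminal edge of the left side, adding the half-edge from $w$ to the terminal gives an ordinary configuration. So by (F1), on the left side $V=0$ and $U=\lim\E[a^jb^k]$, where now $j$ and $k$ count the ordinary crossing interfaces starting below and above $w$. In particular $F(0,s)=G(b)$. On the bottom side $U$ and $V$ do not depend on $a$. By symmetry,
\[
U(r-\bar w;a,b)=V(w;a,b),\quad U(\bar w+i;a,b)=U(w;b,a),\quad V(\bar w+i;a,b)=V(w;b,a).
\]

The points $s$ and $s^*=-\omega^2/s$ have the same $b$. When $s\neq s^*$ they have different $a$, so a function of $s$ may be written uniquely as
\[
f=f^++(a-b)f^-,\qquad\text{with $f^\pm$ depending on $s$ only through $b$.}
\]

\begin{prop}\label{RH}
The function $F$ extends to the strip $0\le\operatorname{Im}w\le1$, continuously, and holomorphically in the interior. The extension $f=F$ satisfies
\begin{equation}\label{rel}
\begin{gathered}
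f(w+r,s)=s\,f(w,s),\qquad f(i-w,s)=f(w,1/s),\\
f^+(-w)=f^+(w),\quad f^-(-w)=\omega f^-(w)\qquad(0\le w\le r).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
The first relation holds for $w$ on the left side, and we use it to extend $F$. For $w\in\Omega$ we then have $F(-\bar w,s)=U+s^{-1}V$. This gives the second relation, since $s\to1/s$ exchanges $a$ and $b$.

Finally, $s=b-\omega(a-b)$ and $s^{-1}=b-\omega^2(a-b)$. So for $w$ on the bottom side, $F^+(\pm w)=U+bV$, $F^-(w)=-\omega V$ and $F^-(-w)=-\omega^2V$.
\end{proof}

The last line of \eqref{rel} shows that $f^+$ and $w^{-2/3}f^-$ extend to even holomorphic functions near $0$, the singularities being removable. The next lemma links this expansion to the dependence on $\lambda$.

\begin{lem}\label{corner}
$G$ has a left derivative in $\lambda$, and in terms of this derivative
\[
F^+(w)=G(b)+\tfrac34\mu\,\vartheta G(b)\,w^2+O(w^4).
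\]
\end{lem}

\begin{proof}
Take $w=i\eps$, with $j$ and $k$ as in the description of $U$ on the left side. Since $a^2=1+b(a-b)$, we have $(a^j)^+=1,b,1$ for $j=0,1,2$. Thus the contribution to $F^+(i\eps)$ of a configuration with $j\le2$ is $b^{\,\nu-2\lfloor j/2\rfloor}$.

If $j\ge3$, three disjoint paths of alternating colours join $[0,i\eps]$ to the union of the right and top sides. The corresponding quad has cross-ratio $O(\eps^2)$. By (F2) and (F3), this event has limiting probability $O(\eps^4)$. H\"older's inequality and (F4) now give
\[
F^+(i\eps)=\lim\E\bigl[b^{\,\nu-2\lfloor j/2\rfloor}\bigr]+O(\eps^3).
\]

The number $\nu$ is twice the number of open crossing clusters not attached to an open top face, plus one if the top face is open. These clusters lie between the first and second crossing interfaces, the third and fourth, and so on. Exactly $\lfloor j/2\rfloor$ of them fail to touch $[i\eps,i]$. Hence $\nu-2\lfloor j/2\rfloor$ is the analogue of $\nu$ for the quad in which the marked point $0$ is moved to $i\eps$. By (F3) and \eqref{nu}, the last limit is $G(b,\lambda_\eps)$, where $\lambda_\eps$ is the cross-ratio of that quad.

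The Schwarz--Christoffel map onto $\Omega$ is
\[
w=\frac1{\pi\theta_3^2}\int_\lambda^X\frac{dX}{\sqrt{X(X-\lambda)(1-X)}} .
\]
It gives $\lambda_\eps=\lambda-\frac34\mu\lambda(1-\lambda)\eps^2+O(\eps^4)$. As $F^+$ is even and holomorphic at $0$, the lemma follows.
\end{proof}

\section{Differential equations}

From \eqref{ab} one finds $b^3-b=(s^3-s^{-3})/(3\sqrt3\,i)$. For small $x$, the set
\[
\cO_x:=\{s:\ b^3-b=x\}
\]
therefore consists of six points near the sixth roots of unity. They form three pairs $\{s,s^*\}$, one for each root of $y^3-y=x$. Both $s\to-s$ and $s\to1/s$ map $\cO_x$ to $\cO_{-x}$.

Call a family $f(w,s)$, $s\in\cO_x\cup\cO_{-x}$, \emph{admissible} if it has the properties in Proposition \ref{RH}. Let $\mathbf f(w)$ be the $2\times6$ matrix with columns $(f(w,s),f(w,-s))^t$, $s\in\cO_x$. Then \eqref{rel} gives
\begin{equation}\label{mon}
\mathbf f(w+r)=\sigma_3\mathbf f(w)T_1,\qquad \mathbf f(i-w)=\sigma_1\mathbf f(w)T_2,\qquad
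\mathbf f(-w)=\mathbf f(w)T_3\quad(0\le w\le r),
\end{equation}
where the invertible matrices $T_k$ depend only on $x$. In particular $\mathbf f$ continues analytically across the boundary of the strip, away from the lattice $r\Z+i\Z$.

Call a $2\times2$ matrix function $H$ \emph{twisted} if it is meromorphic on $\C$, has poles only in the lattice, and satisfies
\[
H(w+r)=\sigma_3H(w)\sigma_3,\qquad H(w+i)=\sigma_1H(w)\sigma_1 .
\]
A twisted function without poles is a constant scalar. The trace of a twisted function is elliptic, so its residue at $0$ is traceless.

The Weierstrass function $\wp$ of the lattice takes the values $\mu J_1,\mu J_2,\mu J_3$ at $i/2$, $(r+i)/2$, $r/2$. Hence the odd twisted function with polar part $X/w$, where $X=\sum X_k\sigma_k$, is
\begin{equation}\label{twist}
\sum_kX_k\sigma_k\sqrt{\wp(w)-\mu J_k}=\frac Xw-\frac\mu2(JX)\,w+O(w^3).
\end{equation}

\begin{lem}\label{ode}
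Fix $r$, and let $x$ be small enough.
\begin{enumerate}
\item[(i)] There is a unique operator $L=\partial_w^3+A\partial_w^2+B\partial_w+C$ with $L\bF=0$. Its coefficients are twisted, and $wA$, $w^2B$, $w^3C$ are even and holomorphic at $0$.
\item[(ii)] The residue of $A$ at $0$ is $S/3$, where $\tr S=0$ and $S^2=1$. The indicial matrix of $L$ is
\[
I(\rho)=\rho\left(\rho-\tfrac23\right)\left(\rho-\tfrac73+\tfrac13S\right).
\]
For $\rho=0$ and for $\rho=\frac23$, every $f_0\in\C^2$ occurs in a solution $w^\rho(f_0+f_1w^2+\cdots)$.
\item[(iii)] Every admissible family is a constant multiple of $F$. In particular, an admissible family that vanishes at $w=0$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the determinant of the $6\times6$ matrix with row blocks $\bF,\bF_w,\bF_{ww}$. We first show that $W\not\equiv0$.

For $x=0$, $W$ is a nonzero multiple of the product of the Wronskians of the two triples $F(w,s)\pm F(w,-s)$, $s=1,\omega,\omega^2$. None of these six functions is zero. Indeed, $F(\cdot,s)$ and $F(\cdot,-s)$ have different multipliers under $w\to w+r$, and at $w=0$ one of them takes the positive value $G(0)$ or $G(1)$. Within each triple the multipliers under $w\to w+2r$ are distinct. So each triple is linearly independent, and $W\not\equiv0$. This persists for small $x$.

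After constant column operations, $\bF$ has three columns that are even and holomorphic at $0$, and three that are $w^{2/3}$ times such functions. Within each group we can arrange that one leading coefficient vanishes. The columns are then $w^{\rho_k}h_k(w)$, with $h_k$ even and holomorphic and
\[
(\rho_1,\dots,\rho_6)=(0,0,2,\tfrac23,\tfrac23,\tfrac83).
\]
Let $Y$ be the matrix with row blocks $\bF,w\bF_w,w^2\bF_{ww}$, multiplied on the right by $\diag(w^{-\rho_k})$. It is even and holomorphic at $0$. Since $\sum\rho_k=6$, $\det Y$ is a nonzero constant multiple of $W$.

By \eqref{mon}, $W_w/W$ now extends to an elliptic function whose poles are simple and have positive residues. It therefore has no poles. So $W$ has no zeros and $Y(0)$ is invertible. The columns of $Y(0)$ are $(1,\rho_k,\rho_k(\rho_k-1))\otimes h_k(0)$. Hence each of the pairs $(h_1,h_2)$, $(h_4,h_5)$, $(h_3,h_6)$ is a basis of $\C^2$ at $w=0$.

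Part (i) follows from \eqref{mon} and the formula
\[
(w^3C,\,w^2B,\,wA)=-w^3\bF_{www}\diag(w^{-\rho_k})Y^{-1}.
\]
The first two pairs show that $I(0)=I(\frac23)=0$, which gives the stated form of $I$. The third pair gives $Sh_3(0)=h_3(0)$ and $Sh_6(0)=-h_6(0)$. This proves (ii).

For (iii), write $\mathbf f=H_0\bF+H_1\bF_w+H_2\bF_{ww}$. After the same column operations,
\[
(H_0,\,H_1/w,\,H_2/w^2)=\mathbf f\diag(w^{-\rho_k})Y^{-1},
\]
which is even and $O(w^{-2})$. The $H_k$ are twisted, by \eqref{mon}. Thus $H_2$ is a constant scalar. Since $\mathbf f$ is bounded near $0$, the columns with $\rho_k=0$ show that $H_0$ has no pole. The columns with $\rho_k=\frac23$ show that $H_1$ has residue $H_2/3$. This residue is traceless, so $H_2=0$. Then $H_1$ is odd and has no poles, so $H_1=0$, and $H_0$ is a constant scalar. The last assertion holds because $G(b)\neq0$ for $b$ near $1$.
\end{proof}

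A dot will denote the derivative \eqref{time} at fixed $w$, that is $-\frac{2\pi}3\partial_r=2\mu\vartheta$. Let
\[
\phi(w):=\tfrac13\,\partial_w\log\theta_1(i\pi w\,|\,ir)=\frac1{3w}+\phi_1w+O(w^3),\qquad \phi_1=\frac{\pi^2}9E_2(ir).
\]
This function is odd, $\phi(w+i)=\phi(w)$ and $\phi(w+r)=\phi(w)+2\pi/3$.

\begin{prop}\label{heat}
$F$ and $G$ are smooth in $r$, and $\dot F=F_{ww}+\phi F_w$.
\end{prop}

\begin{proof}
Write $F^r$ to display the dependence on $r$. Let $r_n\to r$. By Lemma \ref{holder}, the sequence $F^{r_n}$ is precompact. For small $x$, every limit is admissible and takes the value $G(b)$ at $0$, so it equals $F^r$ by Lemma \ref{ode}(iii). By Vitali's theorem, $F^r$ is continuous in $r$ for all $s$. Consequently Lemma \ref{ode} holds locally uniformly in $r$. Also the one-sided derivative in Lemma \ref{corner} is continuous, so $G$ is $C^1$.

Fix a small $x$. Choose a smooth odd real function $\psi$ of $\operatorname{Re}w$ that vanishes near $0$ and satisfies $\psi(w+r)=\psi(w)+1$. The difference quotients
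\[
f_\eps(w)=\eps^{-1}\bigl(F^{r+\eps}(w+\eps\psi(w))-F^r(w)\bigr)
\]
satisfy \eqref{rel}. Their values at $0$ converge as $\eps\to0$. Their $\bar\partial$-derivatives converge uniformly, and vanish in a fixed neighbourhood of the lattice.

Consider solutions of \eqref{rel} that are uniformly bounded on $\Omega$, have uniformly bounded $\bar\partial$-derivatives there, and are holomorphic near the lattice. These are precompact in the uniform norm on $\Omega$. Away from the lattice, this follows from the Cauchy--Pompeiu formula after extension by \eqref{mon}. Near $0$ it follows from Montel's theorem for $f^+$ and $w^{-2/3}f^-$, and \eqref{rel} transfers this to the other corners.

If the $f_\eps$ were unbounded, we could normalize them and extract a nonzero admissible family vanishing at $0$. This is excluded by Lemma \ref{ode}(iii). For the same reason any two limit points coincide. So $f_\eps$ converges. Hence $\partial_rF$ exists, and $f=\partial_rF+\psi F_w$ is a continuous solution of \eqref{rel}.

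Now consider
\[
F_{ww}+\phi F_w-\dot F=F_{ww}+\left(\phi-\tfrac{2\pi}3\psi\right)F_w+\tfrac{2\pi}3f .
\]
The left side is holomorphic. The right side satisfies \eqref{rel}, because $\phi-\frac{2\pi}3\psi$ is odd and doubly periodic. The terms in $w^{-4/3}$ cancel, so this family is continuous at $0$ and is admissible. By Lemma \ref{corner} its value at $0$ is $\frac83\cdot\frac34\mu\vartheta G-\dot G=0$. It therefore vanishes.

The equation, integrated in $r$, extends to all $s$ by analytic continuation. Smoothness follows by iterating it.
\end{proof}

It is convenient to assign weights and to use the Serre derivative. In our normalization it acts on a quantity of weight $2k$ by
\[
\nabla:=\vartheta+\tfrac k3(2\lambda-1).
\]
It raises the weight by $2$ and obeys the Leibniz rule. In weight $0$, with $E:=1-\lambda+\lambda^2$,
\begin{equation}\label{nabla}
\nabla f=\lambda(1-\lambda)f',\qquad \nabla^2f=\lambda(1-\lambda)\,\cC f,\qquad
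\nabla^3f-\tfrac29E\nabla f=\lambda^2(1-\lambda)^2\,\cR f .
\end{equation}
We give $G$ and $S$ weight $0$, and $J$ weight $2$. Then $\nabla J=\frac13J^2-\frac23E$.

\begin{thm}\label{system}
For small $x$, locally uniformly in $\lambda$, the matrix $S$ of Lemma \ref{ode} is a top. It is holomorphic in $x$ and equals $\sigma_1$ at $x=0$. Put
\[
M=JS,\qquad Q=\tfrac14(1-S)M(1+S).
\]
For each root $y$ of $y^3-y=x$, the vector $g=(G(y),G(-y))^t$ satisfies
\begin{align}
9(1-S)\nabla g+Qg&=0,\label{lin1}\\
(1+S)\bigl(324\,\nabla^2g+(MQ+4JQ)\,g\bigr)&=0.\label{lin2}
\end{align}
\end{thm}

\begin{proof}
The indicial matrix shows that $B$ has polar part $(S-4)/(9w^2)$, and that $C$ has at most a simple pole. By \eqref{twist},
\[
A=\frac S{3w}-\frac\mu6Mw+\cdots,\qquad B=b_0-\frac49\wp-\frac13A_w,\qquad
C=\frac{C_{-1}}w-\frac\mu2(JC_{-1})w+\cdots,
\]
with $b_0$ scalar and $C_{-1}$ traceless.

Let $\mathcal H=\partial_w^2+\phi\,\partial_w$. By Proposition \ref{heat}, the third-order operator $\dot L+[L,\mathcal H]$ annihilates $\bF$. Its leading coefficient is $3\phi_w-2A_w$, so it equals $(3\phi_w-2A_w)L$. Comparing coefficients of $\partial_w^2$ gives
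\[
\dot A=[A,A_w]+\partial_w\bigl(A_w+2B-3\phi_w+\phi A-A^2\bigr).
\]
Taking residues at $0$, we obtain $\dot S=\frac\mu3[M,S]$. This is \eqref{top}.

Now use a basis of eigenvectors of $S$ for the eigenvalues $+1$ and $-1$, and index components by $\pm$. In this basis write
\begin{equation}\label{frame}
M=\begin{pmatrix}h&6\beta\\6\alpha&-h\end{pmatrix},\qquad\text{so that}\qquad
Q=\begin{pmatrix}0&0\\6\alpha&0\end{pmatrix}.
\end{equation}
We have $Lw^\rho=w^{\rho-3}\bigl(I(\rho)+I_1(\rho)w^2+\cdots\bigr)$, where
\[
I_1(\rho)=-\tfrac\mu6\rho\left(\rho-\tfrac43\right)M+\rho\,b_0+C_{-1}.
\]
By Lemma \ref{ode}(ii), the image of $I_1(0)$ lies in that of $I(2)=\frac89(S-1)$. Likewise the image of $I_1(\frac23)$ lies in that of $I(\frac83)=\frac{16}9(S+1)$. So the first row of $I_1(0)$ and the second row of $I_1(\frac23)$ vanish. Together with $\tr C_{-1}=0$, this gives
\[
C_{-1}=-\tfrac{2\mu}{27}Q,\qquad b_0=\tfrac\mu9h .
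\]

The vector formed by $F^+$ at $b=y$ and at $b=-y$ is a solution $g+g_1w^2+g_2w^4+\cdots$ of $Lf=0$. Hence
\begin{equation}\label{rec}
I(2)g_1+C_{-1}g=0,\qquad I(4)g_2+I_1(2)g_1+\tfrac{\mu^2}{27}(JQ)g=0 .
\end{equation}
Proposition \ref{heat} gives $\dot g=\frac83g_1$ and $\dot g_1=\frac{40}3g_2+2\phi_1g_1$. The classical identity
\[
\left(\frac1{2\pi i}\frac d{dz}-\frac{E_2}6\right)\theta_3^4=\frac{2\lambda-1}6\,\theta_3^8
\]
says that $\dot\mu-2\phi_1\mu=\frac23(2\lambda-1)\mu^2$. Therefore $g_1=\frac34\mu\nabla g$ and $g_2=\frac9{80}\mu^2\nabla^2g$.

Take the second component of the first equation in \eqref{rec}, and the first component of the second. They read
\begin{equation}\label{comp}
3(\nabla g)_-+\alpha g_+=0,\qquad 9(\nabla^2g)_++\alpha\beta g_++\tfrac19\bigl((JQ)g\bigr)_+=0 .
\end{equation}
These are \eqref{lin1} and \eqref{lin2}.

The operator $L$ is holomorphic in $x$, because $\bF$ is and $W$ has no zeros. At $x=0$ the matrix $\sigma_1$ permutes the columns of $\bF$, so it commutes with $L$. Thus $S=\pm\sigma_1$ and $Q=0$. For $y=0$, equation \eqref{lin1} says that $S$ fixes $\Pi_h'\cdot(1,1)^t$. So the sign is $+$.
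\end{proof}

We next put these equations in bilinear form.

\begin{prop}\label{bilinear}
In the setting of Theorem \ref{system}, let $v(\lambda)\neq0$ satisfy $Sv=v$ and $Sv'=-v'$. Then
\[
3\,g'\wedge v=g\wedge v',\qquad 9\,\cC g\wedge v'=g\wedge\cR v .
\]
\end{prop}

\begin{proof}
Define $\tilde v$ by $S\tilde v=-\tilde v$ and $v\wedge\tilde v=1$, and use the basis $(v,\tilde v)$, of weight $0$, in \eqref{frame}. By hypothesis $v'$ is a multiple of $\tilde v$, and hence $\tilde v'$ is a multiple of $v$. Differentiating the eigenvalue equations and using \eqref{top}, we get
\[
\nabla v=\alpha\tilde v,\qquad \nabla\tilde v=\beta v .
\]
The first identity is now the first equation of \eqref{comp}.

Let $Z=JM$. Since $J_1+J_2+J_3=0$, we have $J[X,Y]=-[JX,Y]-[X,JY]$, and so $J[M,S]=-[Z,S]$. Also $Z_{++}=\frac12\tr(SZ)=\frac12\tr M^2=h^2+36\alpha\beta$. From $Q=\frac12(M-hS)+\frac14[M,S]$ we obtain
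\[
(JQ)_{++}=18\alpha\beta,\qquad (JQ)_{+-}=Z_{+-}-3h\beta=:9\gamma .
\]
So the second equation of \eqref{comp} is $9(\nabla^2g)_+=-3\alpha\beta g_+-\gamma g_-$.

On the other hand,
\[
\nabla M=(\nabla J)S+J\nabla S=\tfrac13Z-\tfrac23ES-\tfrac16[Z,S].
\]
In the moving basis, the matrix of $\nabla M$ is the entrywise derivative of \eqref{frame} plus $\left(\begin{smallmatrix}0&-2h\beta\\2h\alpha&0\end{smallmatrix}\right)$. Comparing entries,
\[
\nabla h=\tfrac13h^2+12\alpha\beta-\tfrac23E,\qquad \nabla\alpha=-\tfrac13h\alpha,\qquad
\nabla\beta=\gamma+\tfrac23h\beta .
\]
Differentiating $\nabla v=\alpha\tilde v$ twice now gives
\begin{equation}\label{v3}
\nabla^2v=-\tfrac13h\alpha\,\tilde v+\alpha\beta\,v,\qquad
\nabla^3v-\tfrac29E\nabla v=-3\alpha^2\beta\,\tilde v+\alpha\gamma\,v .
\end{equation}
Hence
\[
g\wedge\left(\nabla^3v-\tfrac29E\nabla v\right)=\alpha(-3\alpha\beta g_+-\gamma g_-)=9\,\nabla^2g\wedge\nabla v .
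\]
By \eqref{nabla}, this is the second identity.
\end{proof}

\section{Higher-order forms}\label{hof}

Let $\HH$ be the upper half-plane. For a character $\chi_1$ of $\Gamma(2)$, set $(f|_{\chi_1}\gamma)(z)=\overline{\chi_1(\gamma)}f(\gamma z)$. Following \cite{DK}, a holomorphic function $f$ on $\HH$ is a modular form of weight $0$, order at most $n$ and type $(\chi_1,\dots,\chi_n)$ if
\[
f|_{\chi_1}(\gamma_1-1)\cdots|_{\chi_n}(\gamma_n-1)=0\qquad\text{for all }\gamma_1,\dots,\gamma_n\in\Gamma(2),
\]
and if it satisfies a condition at the cusps. Our condition is the following. For every $\gamma\in\mathrm{SL}_2(\Z)$, the function $f(\gamma z)$ is a polynomial in $z$ whose coefficients are convergent Laurent series in $e^{\pi iz/3}$ with finite principal parts. This is weak holomorphicity with logarithmic terms allowed. Such terms are excluded in \cite{DK}, but they occur already for $\mathcal N_h$.

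Let $\chi$ be the character of $\eta^4$ on $\Gamma(2)$. It has order three, and it is also the character of $(\lambda(1-\lambda))^{1/3}$ (see \cite[Section 2]{DK}). Let $\cA$ be the set of holomorphic functions on $\HH$ that satisfy the cusp condition and lie in a finite-dimensional $\Gamma(2)$-stable space on which the action is triangular, with powers of $\chi$ on the diagonal. Every element of $\cA$ is a higher-order form whose type consists of powers of $\chi$. We identify elements of $\cA$ with their restrictions to $z=ir$, viewed as functions of $\lambda\in(0,1)$.

The set $\cA$ is an algebra containing $\lambda$ and $(\lambda(1-\lambda))^{\pm1/3}$. It is stable under $d/d\lambda$, which commutes with $\Gamma(2)$, because $d\lambda/dz$ has no zeros in $\HH$. It is also stable under $\int\cdot\,d\lambda$. Indeed, the primitives of the elements of a stable space form an extension of that space by the constants, and the cusp expansions can be integrated term by term. In particular $\ell\in\cA$, and $\cC f\in\cA$ implies $f\in\cA$.

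\begin{thm}\label{modular}
For all $k,m\ge0$, the functions $P_k$, $\PP(N=k)$, $\E[\Phi^m]$ and $\E[N^m]$ belong to $\cA$. Thus, as functions of $z=ir$, they extend to higher-order modular forms of weight $0$ on $\Gamma(2)$. The order of $\E[N^m]$ is at least $m+1$.
\end{thm}

\begin{proof}
Expand the top of Theorem \ref{system} in powers of $x$. Its constant term is $(m_1,m_2,m_3)=(1,0,0)$. By \eqref{euler}, the coefficients $(n_1,n_2,n_3)$ of $x^n$, for $n\ge1$, satisfy
\begin{equation}\label{linearized}
n_1'=0,\qquad n_2'=\frac{n_3}{\lambda(1-\lambda)},\qquad n_3'=\frac{n_2}\lambda,
\end{equation}
up to inhomogeneous terms. These terms are polynomials over $\cA$ in the earlier coefficients. The last two equations of \eqref{linearized} have the solutions
\begin{equation}\label{fund}
(n_2,n_3)=\frac1\lambda(1,\lambda-1)\qquad\text{and}\qquad(n_2,n_3)=\frac\ell\lambda(1,\lambda-1)+(-1,1),
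\end{equation}
whose determinant is $1$. By variation of constants and induction, the entries of $S$ lie in $\cA[[x]]$.

Let $y(x)$ be any of the three roots of $y^3-y=x$, and write $g=\sum g^{(n)}x^n$. At $x=0$ we have $S=\sigma_1$ and $Q=0$. So \eqref{lin1} and \eqref{lin2} express $(1-\sigma_1)(g^{(n)})'$ and $(1+\sigma_1)\,\cC g^{(n)}$ as $\cA$-linear combinations of earlier coefficients and their derivatives. By induction, all $g^{(n)}$ have entries in $\cA$.

Since $x$ is a local coordinate at $y=0,\pm1$, all Taylor coefficients of $G$ at these three points lie in $\cA$. By \eqref{Gdef} and the formulas following it, this proves the first assertion.

We claim that $\E[N^m]\asymp r^{-m}$ as $r\to0$. The rectangle contains about $1/r$ disjoint blocks, each crossed in both colours with probability bounded below. This gives the lower bound. For the upper bound, every crossing traverses one of $O(1/r)$ half-annuli with radii $r/4$ and $r/2$ centred along the left side. The number of disjoint open paths across each of these has a geometric tail, by the RSW and BK inequalities. Minkowski's inequality then proves the claim.

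It follows that the expansion of $\E[N^m]$ at the cusp $0$ has degree at least $m$ in $z$. Its $m$th difference under $z\to z+6$ is therefore nonzero. This translation corresponds to the cube of an element of $\Gamma(2)$, on which $\chi$ is trivial. So the order exceeds $m$.
\end{proof}

\begin{rem}
The densities studied in \cite{SKZ,DK} have the form $(\lambda f')'$, where $f$ is a linear combination of $\Pi_h$, $\Pi_{h\bar v}$ and $\mathcal N_h$. This operation preserves $\cA$. So the corresponding densities of all the functions in Theorem \ref{modular} are higher-order forms as well.
\end{rem}

We can now identify the top that occurs in percolation.

\begin{proof}[Proof of Theorem \ref{main}]
All estimates below are for $\lambda\to0$, and apply separately to each coefficient of a power of $x$. Elements of $\cA$ have convergent expansions in powers of $\lambda^{1/3}$ and $\log\lambda$. So if such an element is $O(\lambda^2)$, its derivative is $O(\lambda)$. Likewise, $P_2\asymp\lambda$ implies that $P_2'$ tends to a positive limit, which we call $\kappa_0/3$.

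Reduce $G(y)+G(-y)$ and $G(y)-G(-y)$ modulo $y^3-y-x$. Let $G^e,G^o\in\cA[[x]]^3$ be their coordinate vectors in the basis $1,y,y^2$. By (F3) and (F4), $P_k\le P_3^{\lfloor k/3\rfloor}$ and $P_3=O(\lambda^2)$. So \eqref{Gdef} gives
\[
G^e=(1-P_1,\ 0,\ P_1)+O(\lambda^2),\qquad G^o=(xP_2,\ 1,\ 0)+O(\lambda^2).
\]
Consequently
\[
\Delta^e:=\det(G^e,G^o,(G^e)')=P_1'+O(\lambda),\qquad
\Delta^o:=\det(G^e,G^o,(G^o)')=-xP_1P_2'+O(\lambda).
\]
Equation \eqref{lin1} is linear and holds for all three roots. So it holds for each of the vectors $(G^e_k+G^o_k,\,G^e_k-G^o_k)^t$. At a given $\lambda$, combine these three equations with the components of the cross product $G^e\times G^o$ as coefficients. The undifferentiated terms cancel, and we find that $S$ fixes $(\Delta^e+\Delta^o,\Delta^e-\Delta^o)^t$.

The fixed line of $S$ is spanned by $(1+u,1-u)^t$, where $u=(m_2+m_3)/(1+m_1)$. Thus $u\Delta^e=\Delta^o$. Since $P_1'\asymp\lambda^{-2/3}$ and $P_1/P_1'\sim3\lambda$, this yields
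\begin{equation}\label{slope}
u=-\kappa_0x\lambda+o(\lambda).
\end{equation}

The top of Proposition \ref{dettop}, with $\xi=\kappa_0x$, has $u=(\tau(-\xi)-\tau(\xi))/(\tau(-\xi)+\tau(\xi))$. It also satisfies \eqref{slope}. Suppose that the two tops first differ at order $x^n$, where necessarily $n\ge1$. The difference $(n_1,n_2,n_3)$ of their coefficients solves \eqref{linearized}, and $n_1=0$ because $S^2=1$. By \eqref{fund}, the corresponding difference $(n_2+n_3)/2$ of the coefficients of $u$ is a nonzero combination of $1$ and $\ell$. This is not $o(\lambda)$, contradicting \eqref{slope}.

So the two tops coincide. Apply Proposition \ref{bilinear} with $v=(\tau(-\xi),\tau(\xi))^t$. It shows that both expressions \eqref{ids}, with $\kappa_0$ in place of $\kappa$, are even near $y=0$. They are entire in $y$, so they are even everywhere.

It remains to find $\kappa_0$. The coefficient of $y$ in the first expression gives
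\begin{equation}\label{dP2}
3P_2'=\kappa_0\bigl((1-\Pi_h)\ell'+3\ell\,\Pi_h'\bigr).
\end{equation}
Integrate over $(0,1)$, using integration by parts in the first term. As $d\Pi_h$ is the Beta$(\frac13,\frac13)$ law, we get
\[
3=4\kappa_0\int_0^1\ell\,d\Pi_h
=4\kappa_0\Bigl[\frac{d}{dt}\log\Gamma(t)\Bigr]_{t=1/3}^{t=2/3}=\frac{4\pi\kappa_0}{\sqrt3}.
\]
Hence $\kappa_0=\kappa$.
\end{proof}

\section{A uniqueness theorem}

The two identities contain the whole sequence $(P_k)$.

\begin{thm}\label{unique}
Let $\tilde P_1,\tilde P_2,\dots$ be $C^2$ functions on $(0,1)$, and define a formal series $\tilde G$ by the last expression in \eqref{Gdef}. Suppose that
\begin{enumerate}
\item[(a)] both expressions \eqref{ids}, formed with $\tilde G$, are even series in $y$, and
\item[(b)] $\tilde P_1(0+)=0$, $\tilde P_1(1-)=1$, and $\tilde P_k=o(\lambda^{1/3})$ as $\lambda\to0$ for each $k\ge2$.
\end{enumerate}
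Then $\tilde P_k=P_k$ for all $k$. Each $P_k$ is obtained from its predecessors by one quadrature if $k$ is even, and by two if $k$ is odd.
\end{thm}

\begin{proof}
We have $\tau=1-\kappa\ell\,y+O(y^2)$ and $\cR\ell=0$. So the coefficient of $y^{2j+1}$ in the second expression determines $\cC\tilde P_{2j+1}$ from $\tilde P_1,\dots,\tilde P_{2j}$. The same coefficient in the first expression determines $\tilde P_{2j+2}'$ from $\tilde P_1,\dots,\tilde P_{2j+1}$.

For $j=0$ we get $\cC\tilde P_1=0$, so $\tilde P_1=\Pi_h$ by (b). At each later step, the difference $\tilde P_k-P_k$ is a linear combination of $1$ and $\Pi_h$. It is $o(\lambda^{1/3})$, so it vanishes.
\end{proof}

\begin{rem}
We record the first cases. Integrating \eqref{dP2} gives \eqref{P2}. The coefficient of $\xi^2$ in the first equation of \eqref{tw1} determines $\tau_2$. By \eqref{v3} we have $v\wedge\cR v=3\lambda(1-\lambda)\,v'\wedge v''$, and the coefficient of $\xi^3$ determines $\cR\tau_3$. The results are
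\[
\tau_2'=\frac{(2-\lambda)\ell-2\lambda}{\lambda(1-\lambda)},\qquad
\cR\tau_2=\frac\lambda{(1-\lambda)^2},\qquad
\cR\tau_3=\frac{(6-6\lambda+\lambda^2)\ell-6\lambda+3\lambda^2}{\lambda(1-\lambda)^2}.
\]
The probability $P_3$ of at least two crossing clusters is then the $O(\lambda^2)$ solution of
\[
\frac9{1-\lambda}\,\cC P_3=9\kappa\,\tau_2'\,\cC P_2+\kappa(1-P_2)\cR\tau_2-\kappa^2(1-\Pi_h)\cR\tau_3 .
\]
Expanding \eqref{ids} at $y=\pm1$ instead gives $\E\lfloor\Phi/2\rfloor=\frac{\sqrt3}{4\pi}\ell$ and
\[
\cC\,\E[N]=\frac{\kappa\lambda}{9(1-\lambda)},\qquad
\cC\,\E[N^2]=\frac{\kappa\lambda}{3(1-\lambda)}+\frac{2\kappa^2}{27}(1-\lambda)\,\cR\tau_3,
\]
where both moments are $\Pi_h+O(\lambda^2)$. The first two of these three formulas are equivalent to the known formulas for $\Pi_{h\bar v}$ and $\mathcal N_h$. The third gives the variance of $N$.
\end{rem}

\begin{rem}
The formulas admit two checks which played no part in their proof. First, the terms of degree less than four in $\cR\tau_3$ cancel, and $\cR\tau_3\sim\lambda^4/30$. The two moment equations then give
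\[
\PP(N\ge2)\sim\frac{\kappa}{30}\lambda^2,\qquad \PP(N\ge3)\sim\frac{\kappa^2}{18900}\lambda^5,
\]
in agreement with the five-arm exponent in (F3). Second, replace $\lambda$ by its leading term $16e^{-\pi r}$ and put $r=1$. The two leading terms become $0.00659$ and $1.43\times10^{-6}$. The simulations of \cite{SK}, for square-lattice bond percolation in a square, gave $0.00658(3)$ and $1.48(21)\times10^{-6}$.
\end{rem}

\end{document}
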